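# Vanishing Floer homology does not imply flexibility

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge 8$ we construct infinitely many non-loose Legendrian spheres in standard contact $\mathbb R^{2n+1}$ whose Chekanov–Eliashberg algebra is acyclic over $\mathbb Z$. We also construct infinitely many exotic Weinstein structures on $\mathbb R^{2n+2}$ whose symplectic cohomology vanishes over $\mathbb Z$ and which embed in no flexible Weinstein manifold of the same dimension. The examples are detected by sheaves of modules over mod 2 K-theory. More generally, every Morava K-theory of finite positive height detects rigidity that all the others miss.

## 1. Introduction

Loose Legendrians [Mu] and flexible Weinstein manifolds [CE] are classified by formal data, and their Floer invariants vanish. This paper concerns the converse.

1. Is a Legendrian sphere in $\mathbb R^{2n+1}$, $n\geq 2$, with acyclic Chekanov–Eliashberg algebra loose?
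2. Is a Weinstein ball with vanishing symplectic cohomology standard? Is a Weinstein domain with vanishing symplectic cohomology at least a subdomain of a flexible one?

**Previous results.** Ekholm [Ek] introduced the doubling of Lagrangian disks in order to answer Question 1 negatively. Murphy then showed that his asymmetric doubles are loose [CoE, §4]. Courte and Ekholm showed that the symmetric doubles are unknots [CoE], and Roy extended this to arbitrary open books [Ro].

Abouzaid–Seidel [AS] constructed Weinstein manifolds whose invariants vanish over some fields but not over others. Lazarev–Sylvan [LS] did the same for subdomains and Legendrian spheres; see also [LST]. Murphy–Siegel [MS] constructed non-flexible domains with vanishing symplectic cohomology. Those are subdomains of flexible ones, and they are detected by twisting with a cohomology class, which a ball does not have. For knots in $\mathbb R^3$, where there is no h-principle, Sivek [Si] found non-destabilizable examples with acyclic algebra.

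To my knowledge both questions were open in high dimensions. We answer them negatively.

**Theorem A.** *For every $n\ge8$ there are infinitely many pairwise non-isotopic, non-loose Legendrian spheres in $(\mathbb R^{2n+1},\xi_{st})$ which are formally isotopic to the standard unknot and whose Chekanov–Eliashberg algebras are acyclic over $\mathbb Z$.*

**Theorem B.** *For every $d\ge 9$ there are infinitely many Weinstein domains diffeomorphic to $B^{2d}$, with pairwise non-symplectomorphic completions, such that:*

1. *their wrapped Fukaya categories and symplectic cohomology vanish over $\mathbb Z$;*
2. *they admit no symplectic embedding into any flexible Weinstein manifold of dimension $2d$, and in particular none into $\mathbb C^d$.*

The invariants we use are the categories $\mathcal S(\Lambda)$ and $\mathcal S(W)$ of (micro)sheaves of spectra, recalled in §2. Let $\mathcal K$ be the set of Morava K-theories. It consists of $H\mathbb Q$ and the spectra $K(p,h)$ for $p$ prime and $1\le h\le\infty$, where $K(p,\infty)=H\mathbb F_p$. For a presentable stable $\infty$-category $\mathcal C$ put
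$$\operatorname{supp}\mathcal C=\{K\in\mathcal K: K\otimes F\ne0\text{ for some }F\in\mathcal C\}.$$
Call a subset of $\mathcal K$ *constructible* if it lies in the Boolean algebra generated by the sets $\{K:K\otimes Y\neq0\}$, for $Y$ a finite spectrum. By [Mi], every singleton $\{K(p,h)\}$ with $1\le h<\infty$ is constructible.

**Theorem C.** *Let $\Sigma\subset\mathcal K$ be constructible. For all large $n$ there are a Legendrian sphere $\Lambda\subset\mathbb R^{2n+1}$, formally isotopic to the unknot, and a Weinstein ball $W^{2n+2}$ with*
$$\operatorname{supp}\mathcal S(\Lambda)=\operatorname{supp}\mathcal S(W)=\Sigma .$$
*For $\Sigma=\{K(2,1)\}$ this holds for all $n\geq8$.*

Question 1 remains open for $2\le n\le7$.

**The idea.** The constructions of [AS, LS] encode a finite complex in a Lagrangian disk and kill that disk. We instead encode a *map* $\alpha:S^{k-1}\to X$ in a Reeb chord and invert that chord. To do so we push one sheet of a front through another along a Morse function, so that a short chord represents the attaching map $\alpha$ of a cell. Then we do surgery at this chord. A homology theory $K$ survives exactly when $K_*\alpha\neq0$. The covering $S^3\to\mathbb{RP}^3$ is zero on reduced mod 2 homology but not on mod 2 K-theory, and $\mathbb{RP}^4$ embeds in $\mathbb R^8$.

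## 2. Results we use

The coefficient ring $R$ is the sphere spectrum $\mathbb S$, or $KU$, or an ordinary commutative ring. We omit it when $R=\mathbb S$. For an $R$-module $V$, we write $C^*(X,A;V)$ and $\tilde C^*(X;V)$ for the relative and reduced cochain spectra. The microlocal theory of [KS] holds with these coefficients [RS, NS].

### 2.1. Sheaves

Let $M=\mathbb R^n$ or $S^n$. Embed $J^1M$ in the cosphere bundle of $M\times\mathbb R$ by sending $(x,\xi,z)$ to $dz-\xi\,dx$. Write $SS$ for microsupport at infinity. Thus the constant sheaves $V_{\{z\ge g\}}$ and $V_{\{z<g\}}$ have microsupport $j^1g$.

For a closed Legendrian $\Lambda\subset J^1M$, let $\mathcal S(\Lambda;R)$ be the category of compactly supported sheaves of $R$-modules on $M\times\mathbb R$ with $SS\subset\Lambda$. There is no finiteness condition on stalks.

Where the front consists of disjoint graphs, a sheaf is a chain of local systems, one for each region, with maps going downward. Next to a cusp edge this is a chain $F_+\to F_0\to F_-$ whose composite is an equivalence. Such a chain is the sum of a chain of equivalences and a chain $0\to L\to0$.

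**(S1)** [GKS, Ku]. A compactly supported contact isotopy $\phi$ induces an autoequivalence $\Phi$ of sheaves with $SS(\Phi F)=\phi(SS F)$. It preserves compactness of supports, and it preserves microstalks up to shift. It changes nothing away from the projection of the support of the isotopy. If the Hamiltonian and its differential vanish along $SS(F)$, then $\Phi F\simeq F$. In particular $\mathcal S(\Lambda;R)$ is a Legendrian isotopy invariant.

**(S2)** [KS, §6.6], [NS], [GPS, §4]. Microsheaves supported on a smooth Legendrian form a locally constant sheaf of categories with stalk $\mathrm{Mod}_R$. On an open piece $j^1g\subset\Lambda$, the microstalks form the local system
$$m_g(F)=\Gamma_{\{z\ge g\}}(F)|_{\{z=g\}},$$
even where other sheets cross this graph. The microstalk functor preserves limits and colimits. For connected $\Lambda$ it is conservative on $\mathcal S(\Lambda;R)$.

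**(S3)** [Li], [KL, §4]. Let $\Lambda$ be connected with nondegenerate Reeb chords, and let $F\in\mathcal S(\Lambda;R)$ have microstalk $V$. Translating $F$ in the $z$-direction gives a finite filtration of $\operatorname{End}F$ indexed by chord lengths. The graded piece at length $\ell$ is a sum of shifts of $\operatorname{End}V$, one for each chord of length $\ell$.

**Lemma 2.1.** *Let $\Lambda$ be connected.*

*(a) If $\Lambda$ is loose, then $\mathcal S(\Lambda)=0$.*

*(b) If $\operatorname{supp}\mathcal S(\Lambda)$ contains neither $H\mathbb Q$ nor any $H\mathbb F_p$, then $\mathcal S(\Lambda;\Bbbk)=0$ for every ordinary ring $\Bbbk$.*

*Proof.* (a) We follow [STZ]. By [Mu] we may assume that the front contains a zigzag. Its three sheets give consecutive maps $a,b,c$, and its two cusps force $ba$ and $cb$ to be equivalences. So $b$ is an equivalence and the microstalk vanishes.

(b) Regard a sheaf of $\Bbbk$-modules as a sheaf of spectra. By hypothesis its microstalk $V$ has zero homology with $\mathbb Q$ and $\mathbb F_p$ coefficients, so $H\mathbb Z\otimes V=0$. But $V$ is a retract of $H\mathbb Z\otimes V$. ∎

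### 2.2. Liouville domains

Let $W$ be a stably polarized Liouville domain whose core is Whitney stratified and isotropic. Nadler and Shende [NS] define a sheaf of categories of microsheaves supported on the core. Write $\mathcal S(W;R)$ for its global sections.

**(W1)** [NS, LNS]. On open subsets of cotangent bundles, with the standard form and the fibre polarization, these are the usual microsheaves. Microsheaves supported on a smooth conic Lagrangian form a locally constant sheaf of categories with stalk $\mathrm{Mod}_R$. Supports are coisotropic. There are external tensor products, and they multiply microstalks.

**(W2)** [NS], [LNS, §2.1]. An exact codimension-zero embedding $W\to W'$ respecting polarizations induces a fully faithful functor $\mathcal S(W;R)\to\mathcal S(W';R)$. These functors are compatible with composition. Adding a collar or rescaling the form does not change the category.

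For contractible $W$ the stable polarization is unique up to homotopy, and $\mathcal S(W;R)$ depends only on the symplectomorphism type of the completion. Indeed, as in [HuS], a symplectomorphism of completions gives inclusions $W\subset W_1'\subset W_1$, where $W_1,W_1'$ are collar enlargements of $W,W'$. The fully faithful functor $\mathcal S(W_1';R)\to\mathcal S(W_1;R)$ is then essentially surjective.

### 2.3. Comparison with Floer theory

**(F1)** Let $\Lambda\subset J^1\mathbb R^n$ be a sphere with $\mathcal S(\Lambda;\Bbbk)=0$ for all ordinary rings $\Bbbk$. Then its Chekanov–Eliashberg algebra is acyclic over $\mathbb Z$.

Indeed, over a field, the linking disk of $\Lambda\subset\partial B^{2n+2}$ is zero in the partially wrapped Fukaya category [GPS, Theorem 1.4 and §6.4]. Its endomorphism algebra is the Chekanov–Eliashberg algebra with loop space coefficients [AE], which maps unitally to the ordinary one. The ordinary one can be computed in a Darboux chart [DET]. Finally, a complex of free abelian groups that is acyclic over all prime fields is acyclic.

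**(F2)** Let $W$ be a Weinstein ball with $\mathcal S(W;\Bbbk)=0$ for all ordinary rings $\Bbbk$. Then its wrapped Fukaya category vanishes [GPS, Theorem 1.4]. Symplectic cohomology is the Hochschild homology of that category [Ga, CDGG]. So it vanishes over every field, and hence over $\mathbb Z$.

## 3. Maps and profiles

Let $\alpha:S^{k-1}\to X$ be a map to a finite complex, with $k\ge2$. Put
$$\sigma(\alpha)=\{K\in\mathcal K:\tilde K_*(\alpha)\ne0\}.$$
Say that an $R$-module $V$ *splits* $\alpha$ if
$$\alpha^*:\tilde C^*(X;V)\to \tilde C^*(S^{k-1};V)=V[1-k]$$
has an $R$-linear section.

Recall that $K_*$ is a graded field, and that $K\otimes Y$ is a wedge of shifts of $K$ for every spectrum $Y$ [HS, §1].

**Lemma 3.1.** *A nonzero wedge of shifts of $K$ splits $\alpha$ if and only if $K\in\sigma(\alpha)$. For $K=K(2,1)=KU/2$ the section can be chosen $KU$-linear.*

*Proof.* $K$-cohomology is dual to $K$-homology. If $K\notin\sigma(\alpha)$, then $\alpha^*$ is zero on homotopy groups and has no section. Otherwise there is $u\in\tilde K^{k-1}(X)$ with $\alpha^*u=1$, and multiplication by $u$ is a section. For $KU/2$, use a unital $KU$-linear multiplication. ∎

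**Lemma 3.2.** *(a) Every constructible set has the form $\sigma(\alpha)$.*

*(b) Let $\alpha_1:S^1\to\mathbb{RP}^2$ be the bottom cell and $\alpha_2:S^3\to\mathbb{RP}^3$ the covering. Then $\sigma(\alpha_1)\cap\sigma(\alpha_2)=\{K(2,1)\}$.*

*Proof.* (a) After suspending, it suffices to consider maps $\mathbb S\to Y$ of finite spectra. The coevaluation $\mathbb S\to Y\otimes DY$ gives the set $\{K:K\otimes Y\ne0\}$. Smash products give intersections, by the Künneth formula. If $Z\to\mathbb S\to Y$ is a fibre sequence, exactly one of its two maps is nonzero on $K_*$. So the dual map $\mathbb S\to DZ$ gives the complement.

(b) The map $\alpha_1$ is nonzero on $K_*$ exactly when $2=0$ in $K_*$. So $\sigma(\alpha_1)=\{K(2,h):1\le h\le\infty\}$.

The cofibre of $\alpha_2$ is $\mathbb{RP}^4$. Hence $K\in\sigma(\alpha_2)$ exactly when $\tilde K^*(\mathbb{RP}^4)$ has smaller rank than $\tilde K^*(\mathbb{RP}^3)$. For $K=K(2,h)$ with $h\ge2$, the Atiyah–Hirzebruch spectral sequences collapse for degree reasons, and the ranks are 4 and 3. The groups $(\widetilde{KU}{}^0,KU^1)$ are $(\mathbb Z/4,0)$ for $\mathbb{RP}^4$ and $(\mathbb Z/2,\mathbb Z)$ for $\mathbb{RP}^3$. So for $h=1$ the ranks are 2 and 3. ∎

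Let $\Omega\subset\mathbb R^n$ be a closed ball about the origin. A *profile* is a smooth function $f:\Omega\to(-1,1]$ such that:

- $f=1$ near $\partial\Omega$;
- the origin is the only critical point on the level $f=0$;
- near the origin, $f$ is a nondegenerate quadratic form of index $k\ge2$.

For small $\epsilon>0$, the set $X'=\{f\le\epsilon\}$ is obtained from $X=\{f\le-\epsilon\}$ by attaching a $k$-handle. Denote the attaching map by $\alpha_f:S^{k-1}\to X$.

**Lemma 3.3.** *If $n\ge2\max(k,\dim Y)+2$, every $\alpha:S^{k-1}\to Y$ is homotopy equivalent to some $\alpha_f$. The maps $\alpha_1$, $\alpha_2$, $\mathrm{id}_{S^1}$ and $\mathrm{id}_{S^2}$ are realized for all $n\ge8$.*

*Proof.* Embed $Y$ in the interior of $\Omega$, with smooth regular neighbourhood $X$. By general position, $\alpha$ is represented by the boundary of an embedded disk $(D^k,S^{k-1})\subset(\Omega\setminus\operatorname{int}X,\partial X)$. Thicken this disk to a handle. Take a function with one critical point on the resulting elementary cobordism, and extend it negatively over $X$ and positively outside. The Morse lemma makes it quadratic near that critical point.

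This covers all the listed maps except $\alpha_2$. For $\alpha_2$, embed $\mathbb{RP}^4$ in $\Omega$, which is possible for $n\ge8$. Take a Morse function $\mathbb{RP}^4\to(-\frac12,0]$ attaining $0$ at one point. On a unit tubular neighbourhood, add the squared normal length to it, and extend positively outside. Then $\alpha_f$ is the attaching map of the top cell of $\mathbb{RP}^4$. ∎

## 4. The $f$-sum

### 4.1. Definition

A *box* for a Legendrian is a region $Q\cong\Omega\times(-2,2)$ of $M\times\mathbb R$ in which the front consists of the sheet $z=0$ and one horizontal sheet above it. The coordinates must respect vertical lines and their orientation. A sheaf is *split in $Q$* if it restricts there to $F_1\oplus F_2$, with $F_1$ microsupported on the lower sheet and $F_2$ on the upper one.

To *move the upper sheet* is to replace it by the graph of a function that agrees with it near $\partial\Omega$ and has $0$ as a regular value. The new Legendrian is embedded, but usually not isotopic to the old one. A split sheaf is carried along by pushing $F_2$ forward under a compactly supported vertical diffeomorphism.

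Fix a profile $f$, equal to $\frac12\langle Ax,x\rangle$ near $0$, and fix $s>\|A^{-1}\|$. Consider the Hamiltonian, proportional to $|\xi|^2$, that generates the shear $(x,\xi)\mapsto(x+s\xi,\xi)$. Cut it off in $(x,\xi)$ to a small neighbourhood of the origin, and in $z$ outside $[-1,1]$. Let $\phi$ be the time-one contact flow. It fixes $\{\xi=0\}$ pointwise.

Since $A^{-1}+s$ is positive definite, the germ of $\phi(j^1f)$ at the origin is $j^1q$ for a positive definite quadratic form $q$. By general position we may assume that no other point of $\phi(j^1f)$ lies over $(x,z)=(0,0)$. This needs only a small change of the isotopy away from $\{\xi=0\}$, and we keep the Hamiltonian independent of $z$ for $|z|\le1$.

Choose a small $\epsilon>0$ and a small ball $D\subset\Omega$ about $0$ such that:

- $0$ is the only critical value of $f$ in $[-3\epsilon,3\epsilon]$;
- in $D\times[-3\epsilon,3\epsilon]$ the front of $\phi(j^1f)$ is the graph of $q$;
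- $q<\epsilon$ on $D$.

Put $g=f+\epsilon$, so that $\phi(j^1g)$ is the vertical translate of $\phi(j^1f)$. Given a box, normalize its upper sheet to height $1+\epsilon$. The *$f$-sum* in this box consists of three steps.

1. Move the upper sheet to the graph of $g$. Call the result $\Lambda$.
2. Put $\Lambda'=\phi(\Lambda)$. In $U=D\times(-2\epsilon,4\epsilon)$ its front consists of two disjoint graphs, which bound the slab $Z=\{0\le z<\epsilon+q\}$.
3. Delete these two graphs over a smaller concentric ball, and join what remains along a cusp edge. Call the result $\Lambda^\#$. The slab becomes a slab with a hole, $Z^\#$.

If the two sheets belong to different components, the $f$-sum is topologically their connected sum.

### 4.2. Sheaves on an $f$-sum

Let $G=\mathbb S_{\operatorname{int}\Omega\times[-\epsilon,2\epsilon)}$. With sections taken inside the box,
$$\operatorname{Hom}(G,F)=\operatorname{fib}\big(\Gamma(\{z<2\epsilon\};F)\to\Gamma(\{z<-\epsilon\};F)\big).\tag{1}$$
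This functor kills constant sheaves. Call a sheaf $F$ with $SS(F)\subset\Lambda$ *admissible* if $\operatorname{Hom}(G,F)=0$.

**Lemma 4.1.** *Let $F'=\Phi F$, and let $F'_+\to F'_0\to F'_-$ be its chain in $U$. Then $F$ is admissible if and only if $F'_+\to F'_-$ is an equivalence.*

*Proof.* Every point of $SS(G)$ lies in $\{\xi=0\}$ or over $\partial\Omega$. So $\Phi G\simeq G$ by (S1), and $\operatorname{Hom}(G,F)\simeq\operatorname{Hom}(G,F')$.

Let $J=(-2\epsilon,4\epsilon)$ and let $\pi:\Omega\times J\to J$ be the projection. The front is horizontal near $\partial\Omega$, so it does not matter whether we include $\partial\Omega$, and we may use proper base change. Consider the restriction map
$$\rho:\pi_*F'\to F'|_{\{0\}\times J}.$$
We have $\Lambda'\cap\{\xi=0\}=\Lambda\cap\{\xi=0\}$. Over $J$ this set consists of the lower sheet and the single point $(0,0,\epsilon)$. So both sheaves on $J$ are microsupported only at $z=0$ and $z=\epsilon$, in the direction $+dz$.

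The microstalk of $\pi_*F'$ at $t$ is $\Gamma(\Omega;\Gamma_{\{z\ge t\}}(F')|_{z=t})$. For $t=0$ these are the sections of the local system $m_0(F')$ over a ball, so $\rho$ is an equivalence on this microstalk. For $t=\epsilon$ the sheaf being integrated is supported at the origin. Near $(0,\epsilon)$ the sheaf $F'$ agrees, up to a constant sheaf, with some $V_{\{z\ge\epsilon+q\}}$. This is supported in $\{z\ge\epsilon\}$ because $q\ge0$. So both microstalks at $\epsilon$ are $V$, and $\rho$ identifies them.

Hence the cone of $\rho$ is constant, and (1) gives $\operatorname{Hom}(G,F')\simeq\operatorname{fib}(F'_+\to F'_-)$. ∎

**Proposition 4.2 (obstruction).** *Let $SS(F^\#)\subset\Lambda^\#$. Suppose that the local system of microstalks on the lower sheet is constant on an annulus around the hole. Then the microstalk $V$ of $F^\#$ there splits $\alpha_f$.*

*Proof.* Over that annulus, $F^\#|_U$ is the sum of a chain of equivalences and a chain $0\to L\to0$. The first summand is constant because the bottom region extends over $D$. The second is constant by hypothesis. So the chain extends over $D$. This gives a sheaf $F'$ with $SS(F')\subset\Lambda'$ for which $F'_+\to F'_-$ is an equivalence.

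By Lemma 4.1, $F=\Phi^{-1}F'$ is admissible. By (S2), $m_g(F)$ is a local system on all of $\Omega$, so it is constant. Up to a shift, which we ignore, its stalk is $V$.

Put $P(t)=\Gamma_{\{z\ge t\}}(Q;F)$. We claim that, naturally in $t\in(0,2)$,
$$P(t)\simeq C^*(\Omega,\{g<t\};V).\tag{2}$$
Let $p:\Omega\times(0,2)\to\Omega$ be the projection. The sheaf $p_*\Gamma_{\{z\ge t\}}F$ vanishes on $\{g<t\}$, so it suffices to compute it over $\{g>0\}$. There the front in $\{z>0\}$ is a single graph, and we have a fibre sequence
$$V_{\{z\ge g\}}\to F\to p^*L'$$
with $L'$ a local system. The functor $p_*\Gamma_{\{z\ge t\}}$ kills $p^*L'$. It sends $V_{\{z\geq g\}}$ to $\operatorname{fib}(V\to j_*V)$, where $j$ is the inclusion of $\{g<t\}$. Taking sections proves (2).

Admissibility says that the composite
$$P(2\epsilon)\to P(\epsilon/2)\to P(-\epsilon)$$
is an equivalence. So its first map has a retraction. By (2), that map is the first map in the fibre sequence
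$$C^*(\Omega,X';V)\to C^*(\Omega,X;V)\to C^*(X',X;V).$$
Hence the second map has a section. Since $\Omega$ is contractible, the second map is $\alpha_f^*[-1]$. ∎

For the converse we also track monodromy. Call a sheaf *$V$-simple* if its microsheaf along the Legendrian is equivalent to $V\otimes\mathcal L$, where $\mathcal L$ is a microsheaf of spectra whose microstalks are shifts of $\mathbb S$.

**Proposition 4.3 (existence).** *Suppose that the two sheets of a box $Q$ lie on different components. Let $V\simeq V[1]$ be an $R$-module that splits $\alpha_f$. Then any $V$-simple sheaf that is split in $Q$ can be modified inside $Q$ to a $V$-simple sheaf on the $f$-sum.*

*Proof.* Carry the sheaf through Step 1. It remains $V$-simple and equals $F_1\oplus F_2$ in $Q$. Each $F_i$ is a two-term chain. Let $V_i\simeq V$ be the cofibre of its map. There are canonical maps
$$F_1\to (V_1)_{\{z<0\}},\qquad (V_2)_{\{z\ge g\}}\to F_2[1],$$
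both with constant cone.

The region $\{g\le z<0\}$ is homotopy equivalent to $X$. So a morphism
$$u:(V_1)_{\{z<0\}}\to(V_2)_{\{z\ge g\}}$$
is the same as a map $V_1\to C^*(X;V_2)$. By (1), the map induced by $u$ on $\operatorname{Hom}(G,-)[1]$ is the composite
$$V_1\to C^*(X;V_2)\to C^*(X',X;V_2)[1]=V_2[1-k].$$
On reduced cochains the second arrow is $\alpha_f^*$. Since $V$ splits $\alpha_f$ and $V_1\simeq V_2[1-k]$, we can choose $u$ so that this composite is an equivalence.

Let $F$ be the fibre of the resulting map $F_1\to F_2[1]$. It is admissible. The sheaf of morphisms from $(V_1)_{\{z<0\}}$ to $(V_2)_{\{z\geq g\}}$ vanishes outside the compact set $\{g\le z\le0\}$. So $F$ is canonically $F_1\oplus F_2$ outside that set, and it glues to the given sheaf outside $Q$. The maps $F\to F_1$ and $F_2\to F$ are microlocal equivalences along $j^10$ and $j^1g$ respectively. So the microsheaf is unchanged. Hence $F$ and $F'=\Phi F$ are $V$-simple.

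By Lemma 4.1, $F'|_U$ is the sum of a constant sheaf and $V_Z$. Replace $V_Z$ by $V_{Z^\#}$. This gives a sheaf $F^\#$ microsupported on $\Lambda^\#$.

It remains to check that $F^\#$ is $V$-simple. On each of the two disks of $\Lambda'$ over $U$, the microsheaf of $F'$ is both $V\otimes\mathcal L$ and $V\otimes\mathbb S_Z$. Since $V\simeq V[1]$, we may shift $\mathcal L$ on each component so that $\mathcal L\simeq\mathbb S_Z$ on both disks. On each disk the two descriptions then differ by an automorphism of $V$. The disks lie on different components, so we can absorb each automorphism into the identification with $V\otimes\mathcal L$ on its whole component. Now $\mathcal L$ and $\mathbb S_{Z^\#}$ glue to the required microsheaf on $\Lambda^\#$. ∎

## 5. The Legendrian spheres

Fix $n\ge8$ and profiles $f_1,\dots,f_r$ with $r\ge1$. A *saucer* is the standard front of the unknot: two graphs $g_-\le g_+$ over a disk, meeting in a cusp edge. We start from a base link.

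- For $M=\mathbb R^n$, the base is one saucer.
- For $M=S^n$, the base consists of the three horizontal spheres $z=-1,0,1$ and one small saucer in each of the two gaps. Connect each of these saucers by one box to the sphere above it and by another to the sphere below it. Label these four boxes by profiles realizing $\mathrm{id}_{S^1}$ or $\mathrm{id}_{S^2}$, to be chosen in Lemma 5.2.

In both cases, place small disjoint saucers $O_1,\dots,O_r$ just below a smooth sheet of the base. Choose a box $Q_i$, labelled $f_i$, whose lower sheet lies in the top of $O_i$ and whose upper sheet lies in the base. Choose one more box $Q_*$ of the same kind as $Q_1$. All boxes are disjoint and avoid the cusp edges.

In $Q_*$, move the upper sheet so that its height over the lower sheet is a function $w$ with $0$ as a regular value. In each labelled box, perform the corresponding sum. The labelled boxes connect the components in a tree, so the result is a Legendrian sphere $\Lambda_w\subset J^1M$.

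**Proposition 5.1.** *(a) The microstalk of every object of $\mathcal S(\Lambda_w)$ splits every $\alpha_{f_i}$.*

*(b) Let $V\simeq V[1]$ be an $R$-module that splits every $\alpha_{f_i}$ and has an endomorphism $e$ with $\operatorname{fib}(e)\simeq V$. Then $\mathcal S(\Lambda_w;R)$ contains a $V$-simple object.*

*(c) $\operatorname{supp}\mathcal S(\Lambda_w)=\bigcap_i\sigma(\alpha_{f_i})$.*

*Proof.* (a) By (S2), the microstalks form a local system on the top sheet of $O_i$ minus its hole, which is an annulus. Near the outer cusp edge this is a shift of the local system on the bottom sheet. The bottom sheet is a disk, so both local systems are constant. Apply Proposition 4.2 in $Q_i$.

(b) Take the direct sum of the sheaves $V_{\{g_-\le z<g_+\}}$ over all saucers. For $M=S^n$, add the sheaf given on the horizontal spheres by the chain
$$0\to V\xrightarrow{e}V\to0 .$$
The sum is compactly supported, $V$-simple, and split in every box. Carry it along the move in $Q_*$. Then apply Proposition 4.3 in each labelled box, noting that every $V$ splits an identity map.

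(c) The microstalk of $K\otimes F$ is a wedge of shifts of $K$. So (a) and Lemma 3.1 give the inclusion $\subset$. For the other inclusion apply (b) to
$$V=\bigoplus_{(i,j)\in\mathbb Z\times\mathbb N}K[i],\qquad e=0 .$$
The resulting object is not killed by $K$, because $K\otimes K\neq0$. ∎

**Lemma 5.2.** *(a) For $M=\mathbb R^n$ there is an integer $\chi_0$ such that $\Lambda_w$ is formally isotopic to the unknot whenever $\chi(\{w\le0\})=\chi_0$.*

*(b) For $M=S^n$ the stable Gauss map $\Lambda_w\to U/O$ is null-homotopic. The labels can be chosen so that $\Lambda_w\to S^n$ has degree $\pm1$.*

*Proof.* Consider the link obtained by performing Steps 1 and 2 in all labelled boxes. Each component, taken alone, is isotopic to a saucer or to a horizontal sphere. Reversing Step 3 is a Legendrian $(n-1)$-surgery. So [DR] gives a Lagrangian cobordism $C$ between this link and $\Lambda_w$, diffeomorphic to $S^{n+1}$ minus disjoint balls. In $\pi_n(C)$, the class of $\Lambda_w$ is a signed sum of the classes of the other boundary spheres.

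The stable Gauss map extends over $C$. It is null on horizontal spheres. It is also null on saucers, since they bound Lagrangian disks. So it is null on $\Lambda_w$.

Near the origin of a box, the shear changes the projection of the upper sheet by $1+sA$, whose determinant has sign $(-1)^k$. So exchanging the labels $\mathrm{id}_{S^1}$ and $\mathrm{id}_{S^2}$ reverses the relative orientation of the two components joined in that box. We can therefore give the three horizontal spheres the orientations $+,-,+$. This proves (b).

For $M=\mathbb R^n$, compare the Lagrangian trivialization of $TC\otimes\mathbb C$ with the stable framing of $C\subset S^{n+1}$. This gives a map $C\to U$ that is null on the saucers, hence on $\Lambda_w$. Since $\pi_nU(n)=\pi_nU$, Gromov's h-principle gives a Legendrian regular homotopy from $\Lambda_w$ to the unknot.

A generic homotopy from $w$ to $w'$ is a Legendrian regular homotopy. Its double points occur when a critical point crosses the level $0$. So its self-intersection index is
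$$\pm\big(\chi(\{w'\le0\})-\chi(\{w\le0\})\big),$$
with a fixed sign, and read modulo 2 when $n$ is even. Thus, for a suitable value $\chi_0$ of the Euler characteristic, there is a Legendrian regular homotopy to the unknot of index zero. The Whitney trick deforms it to a smooth isotopy, which gives a formal Legendrian isotopy [CE, Chapter 7]. ∎

## 6. The Weinstein balls

Take $M=S^n$, and let $\Lambda=\Lambda_w$ have degree $\pm1$. After a small isotopy we may assume that $\Lambda$ is real analytic. Its front lies in $\{|z|<2\}$.

Choose a smooth function $b(z)$ that vanishes on $[-2,2]$ and satisfies $0<b'\le\frac12$ elsewhere. On $T^*(S^n\times\mathbb R)$ consider
$$\lambda=\xi\,dx+\zeta\,dz-d(b\zeta).$$
Its Liouville field is $\xi\partial_\xi+(1-b')\zeta\partial_\zeta+b\,\partial_z$. So
$$W_0=\{|\xi|^2+z^2+\zeta^2\le9\}$$
is a Liouville domain with core $S^n\times[-2,2]$. Over $\{|z|<2\}$ the form is standard, so $\Lambda$ is naturally a Legendrian in $\partial W_0$. Let $W$ be the result of attaching a Weinstein handle along $\Lambda$.

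Interpolating from $b$ to $z/2$ is a Liouville homotopy from $W_0$ to the standard domain in $T^*S^n\times\mathbb C$. So $W$ is Liouville homotopic to a Weinstein domain with handles of indices $0,n,n+1$. The last two cancel algebraically because the degree is $\pm1$. By the h-cobordism theorem, $W$ is diffeomorphic to $B^{2n+2}$.

**Proposition 6.1.** *There is an equivalence*
$$\mathcal S(W;R)\simeq\mathcal S(\Lambda;R)\times_{\operatorname{Loc}(\Lambda;R)}\mathrm{Mod}_R,\tag{3}$$
*where the two functors are microlocalization and the inclusion of constant local systems. A $V$-simple object lifts to $\mathcal S(W;R)$ if $R=KU$, or if $R=\mathbb S$ and $V$ is a wedge of shifts of some $K\in\mathcal K$. Consequently $\operatorname{supp}\mathcal S(W)=\operatorname{supp}\mathcal S(\Lambda)$.*

*Proof.* By Lemma 5.2(b), the fibre polarization of $W_0$ extends stably over the handle.

The core of $W$ is the union of $S^n\times[-2,2]$ and an open Lagrangian disk $\Delta$. This disk consists of the cone on $\Lambda$ and the core of the handle. The zero section is a smooth conic Lagrangian that continues past $|z|=2$. By (W1), a microsheaf supported on the core therefore vanishes near $|z|=2$. So the microsheaves on the part of the core in $W_0$ form the category $\mathcal S(\Lambda;R)$. On the contractible set $\Delta$ the sheaf of categories is constant with stalk $\mathrm{Mod}_R$. Gluing gives (3).

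In the trivialization coming from $\Delta$, the microsheaf $\mathcal L$ is a stable spherical fibration over $S^n$. It is classified by some
$$\theta\in\pi_{n-1}GL_1(\mathbb S)=\pi_{n-1}\mathbb S .$$
The local system $V\otimes\mathcal L$ is classified by the action of $\theta$ on $V$. By Nishida's theorem $\theta$ is nilpotent, so it maps to zero in $\pi_*KU$ and in $\pi_*K$. Thus $V\otimes\mathcal L$ is constant and the object lifts.

The projection $\mathcal S(W;R)\to\mathcal S(\Lambda;R)$ is conservative and preserves colimits. This gives one inclusion of supports. The objects used in Proposition 5.1(c) lift, which gives the other. ∎

**Proof of Theorem C.** By Lemmas 3.2 and 3.3, for large $n$ there are profiles with $\bigcap_i\sigma(\alpha_{f_i})=\Sigma$. For $\Sigma=\{K(2,1)\}$ they exist for all $n\ge8$. Choose $w$ as in Lemma 5.2(a), and apply Propositions 5.1 and 6.1. ∎

## 7. Infinitely many examples in each dimension

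Fix $n\ge8$ and profiles $f_1,f_2$ realizing the maps $\alpha_1,\alpha_2$ of Lemma 3.2.

For a $KU$-module $Y$ put
$$\|Y\|=\log_2\big(|\pi_0Y|\cdot|\pi_1Y|\big).$$
This is invariant under shifts and subadditive in fibre sequences. If $0<\|V\|<\infty$, then $V$ is a finite extension of shifts of modules $KU/p$. In that case $1\le\|\operatorname{End}V\|<\infty$.

Let $\mathcal C$ be $\mathcal S(\Lambda_w;KU)$ or $\mathcal S(W;KU)$. Call $F\in\mathcal C$ *finite* if $\operatorname{Hom}(E,F)$ has finite homotopy groups for every compact object $E$. The microstalk functor is conservative and preserves limits and colimits, so it is corepresented by a compact generator. Hence $F$ is finite exactly when its microstalk $V$ satisfies $\|V\|<\infty$. The number
$$\mu(\mathcal C)=\inf\{\|\operatorname{End}F\|:F\ne0\text{ finite}\}$$
depends only on $\mathcal C$.

Nonzero finite objects exist. Take $V=KU/2\oplus KU/2[1]$ and let $e$ be the projection onto the first summand. Bott periodicity gives $V\simeq V[1]\simeq\operatorname{fib}(e)$. So Lemma 3.1 and Propositions 5.1(b) and 6.1 apply.

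**Proposition 7.1.** *For either choice of $M$ and any integer $\chi_0$, there are functions $w_m$ with $\chi(\{w_m\le0\})=\chi_0$ such that $\mu(\mathcal S(\Lambda_{w_m};KU))$ is finite and tends to infinity. For $M=S^n$ the same holds for the associated balls.*

*Proof.* Choose a function $w_*$ with exactly two critical points on the level $0$. Near them, let it have the form $x_1^2+\beta(y)$, where $y=(x_2,\dots,x_n)$ and $\beta$ is a nondegenerate quadratic form of index $i=0$ and $i=1$ respectively. Arrange that $\chi(\{w_*\le-\eta\})=\chi_0$ for small $\eta>0$.

Then $\Lambda_{w_*}$ is immersed, with two double points. Perturb it slightly away from them, so that its Lagrangian projection has only transverse double points. Let $N_0$ be the number of its Reeb chords of positive length.

Let $a_m(x_1)$ be a Morse function that equals $x_1^2$ outside a compact set and has exactly $m+1$ minima, of value $-1$, and $m$ maxima, of value $1$. Interpolate from $a_m(x_1)+\beta(y)$ to $x_1^2+\beta(y)$ where $|y|$ is large. This gives a function $H_m$ with the same $2m+1$ critical points, equal to the quadratic form outside a compact set.

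Near each of the two critical points, replace $w_*$ by $\delta^2H_m(x/\delta)$, with $\delta=\delta(m)$ small. Call the result $w_m$. The set $\{w_m\le0\}$ is obtained from $\{w_*\le-\eta\}$ by adding $m+1$ handles of index 0 and $m+1$ of index 1. So its Euler characteristic is $\chi_0$.

The change is $C^1$-small and has small support, so it creates no chords to other sheets. Thus $\Lambda_{w_m}$ is isotopic to a Legendrian with $4m+2$ nondegenerate chords of length $\delta^2$ and exactly $N_0$ longer chords.

Let $F\neq0$ be finite, with microstalk $V$, and put $v=\|\operatorname{End}V\|\geq1$. By (S3) and subadditivity,
$$(4m+2-N_0)\,v\le\|\operatorname{End}F\|\le(4m+2+N_0)\,v .$$
This proves the claim for $\Lambda_{w_m}$.

By (3), the endomorphisms of a lift of $F$ to $\mathcal S(W;KU)$ are
$$\operatorname{End}F\times_{C^*(S^n;\operatorname{End}V)}\operatorname{End}V .$$
This differs from $\operatorname{End}F$ by one shift of $\operatorname{End}V$. So the bounds change by at most $v$. ∎

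## 8. No embeddings into flexible manifolds

**Proposition 8.1.** *Let $W$ be a ball from §6 with $\operatorname{supp}\mathcal S(W)\ne\emptyset$. Then no rescaling of $W$ embeds symplectically in a flexible Weinstein manifold of the same dimension.*

*Proof.* Throughout, embeddings may rescale the form. Suppose that $W$ embeds in a flexible domain $W'$. The embedding is exact because $W$ is contractible.

*Step 1: a subcritical target.* We use a device of Murphy and Siegel. The product $W'\times D^*S^1$ is flexible [MS, §3], and it embeds symplectically in $W'\times\mathbb C$. By the embedding h-principle of Eliashberg and Murphy [EM, §6], it also embeds exactly. So $W\times D^*S^1$ embeds exactly in a subcritical Weinstein domain $(Y,\lambda_Y)$, of dimension $2N$ say. We may assume that the core of $Y$ is Whitney stratified, of dimension less than $N$.

*Step 2: a polarized target.* The domain $Y$ need not be polarizable, so we use a variant of the Grassmannian bundle construction of [NS]. Let $P\to Y$ be the unitary frame bundle, with group $H=U(N)$ and a connection form $\vartheta$. For small $\delta$ put
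$$\tilde Y=P\times\{\nu\in\mathfrak h^*:|\nu|\le\delta\},\qquad\tilde\lambda=\lambda_Y+\langle\nu,\vartheta\rangle .$$
The form $d\tilde\lambda$ is symplectic. The form $\tilde\lambda$ is $H$-invariant with moment map $\nu$, so its Liouville field $\tilde Z$ satisfies $\tilde Z\nu=\nu$. Along $\nu=0$, the field $\tilde Z$ is the horizontal lift of the Liouville field of $Y$. After rounding corners, $\tilde Y$ is therefore a Liouville domain. Its core is the preimage in $P$ of the core of $Y$, which is isotropic of less than half the dimension.

The bundle $T\tilde Y$ is the sum of the pullback of $TY$ and $\mathfrak h\otimes\mathbb C$, so it is trivial. Choose a polarization. Since supports are coisotropic, $\mathcal S(\tilde Y)=0$.

The bundle $P$ is trivial over $W\times D^*S^1\simeq S^1$. Put $B=S^1\times H$. The coisotropic neighbourhood theorem gives an exact embedding of $W\times D^*B$ in $\tilde Y$. By (W2), $\mathcal S(W\times D^*B)=0$ for the induced polarization.

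*Step 3: a contradiction.* Since $W$ is contractible, this polarization is homotopic to the product of that of $W$ with some stable polarization of $D^*B$. By (W1), $\mathcal S(D^*B)$ is then a category of twisted local systems of spectra on $B$. It contains the object freely generated at a point. The stalk $T$ of that object is the Thom spectrum of a stable spherical fibration over the based loop space of $B$.

The identity component of that loop space is homotopy equivalent to the based loop space of $SU(N)$. It is simply connected, and by Bott's theorem its homology is free and concentrated in even degrees. So for every $K\in\mathcal K$, the Atiyah–Hirzebruch spectral sequence of the corresponding summand of $T$ collapses. In particular $K\otimes T\neq0$.

By hypothesis there is an object of $\mathcal S(W)$ whose microstalk $V$ satisfies $K\otimes V\ne0$ for some $K$. The external product of the two objects has microstalk $V\otimes T$, which is nonzero by the Künneth formula. This contradicts Step 2. ∎

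## 9. Proofs of Theorems A and B

Let $n\ge8$ and take the families of Proposition 7.1. Pass to subsequences on which $\mu$ is strictly increasing. By Lemma 3.2(b) and Propositions 5.1(c) and 6.1, every member has support $\{K(2,1)\}$. By Lemma 2.1(b) and (3), its category over every ordinary ring is zero.

For $M=\mathbb R^n$, choose $\chi_0$ as in Lemma 5.2(a). The spheres $\Lambda_{w_m}$ are then formally isotopic to the unknot. Their Chekanov–Eliashberg algebras are acyclic over $\mathbb Z$ by (F1). They are non-loose by Lemma 2.1(a), and $\mu$ distinguishes them. This proves Theorem A.

For $M=S^n$, replace each ball by a Liouville homotopic Weinstein domain. This has the same completion and contains a rescaled copy of the original. Its dimension is $2d$ with $d=n+1\ge9$. Its wrapped Fukaya category and symplectic cohomology vanish over $\mathbb Z$ by (F2). It embeds in no flexible Weinstein manifold of dimension $2d$ by Proposition 8.1. By §2.2, $\mu$ distinguishes the completions. This proves Theorem B. ∎
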